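\documentclass[reqno]{amsart}

\usepackage{a4wide}
\usepackage{color}
\usepackage{mathrsfs}
\usepackage{mathtools}
\usepackage{amsmath}
\usepackage{amssymb}
\numberwithin{equation}{section}
\usepackage[colorlinks,citecolor=green,linkcolor=red]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{{\sf M}}
\newcommand{\A}{{\sf A}}
\newcommand{\Leb}{{\sf L}}
\newcommand{\IG}{{\sf I}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Haus}{\mathcal{H}}
\newcommand{\sfd}{{\sf d}}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\spt}{{\rm spt}}
\newcommand{\cur}[1]{[\![#1]\!]}
\newcommand{\fr}{\penalty-20\null\hfill\(\blacksquare\)}
\newcommand{\step}[2]{\par\smallskip\noindent{\color{blue}\textsc{Step #1:} #2.}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
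\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Lebesgue area and integral metric currents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the Lebesgue area of any continuous map from a closed oriented manifold of dimension \(k\geq3\) to \(\R^n\) is the least mass of an integral metric cycle representing the fundamental class in the middle space of the map. We then settle the problem, left open by Federer's work of 1955--61, of whether Lebesgue area is always the average of the areas of the projections. This fails whenever \(3\leq k<n\). It fails even for embeddings: we construct a topological \(k\)-torus of finite positive area all of whose linear projections to \(\R^k\) have area zero. We also show that Chogoshvili's conjecture is false for \(k\)-cells, and that a metric \(k\)-sphere of finite Hausdorff measure need not support a non-zero integral \(k\)-cycle.
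\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Lebesgue defined the area of a continuous surface by relaxation. If \(X\) is a compact \(k\)-manifold and \(f\colon X\to\R^n\) is continuous, then \(\Leb(f)\) is the smallest lower limit of the areas of piecewise linear maps converging uniformly to \(f\). The definition gives no way of computing \(\Leb(f)\) from \(f\), and finding one was the central task of area theory. For \(k=2\) this was achieved through the work of Rad\'o, Cesari \cite{Cesari}, Federer and others. In higher dimensions the main results are due to Federer \cite{Fed52,Fed55,Fed61}, partly with Demers \cite{DF}, and they can be summarised as follows:
\begin{itemize}
\item[\((\rm i)\)] If \(X\) is oriented and \(\Leb(f)<\infty\), then \(\Leb(f)\) is the total variation of a current-valued measure on the \emph{middle space} of \(f\), that is, the space of connected components of its fibres.
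\item[\((\rm ii)\)] The integral-geometric formula holds:
\begin{equation}\label{eq:IG}
\Leb(f)=\IG(f)\coloneqq\frac1{\beta_{n,k}}\int\Leb(p\circ f)\,\d p.
\end{equation}
Here \(p\) ranges over the orthogonal projections \(\R^n\to\R^k\), and \(\beta_{n,k}\) is the constant which makes the formula true for smooth maps.
\end{itemize}
Both statements were proved under the assumption that
\begin{equation}\label{eq:hyp}
k\leq2\qquad\text{or}\qquad\Haus^{k+1}\big(f(X)\big)=0.
\end{equation}
Later contributions, such as \cite{GZ,Gariepy}, keep this assumption or replace it by Sobolev regularity of the map. To our knowledge it has remained undecided whether \eqref{eq:IG} holds for all continuous maps when \(k\geq3\), and no representation of the area of a general continuous map was available.

In this paper we answer both questions. Our strategy is borrowed from Bonicatto, Del Nin and Pasqualetto \cite{BDP}. To decompose an integral current in an arbitrary complete metric space, they place the space inside a Banach space, take limits there with the help of the isoperimetric inequality, and find that the limits are supported in the space they started from. We treat the middle space in this way. It may be infinite-dimensional, and the maps approximating \(f\) do not factor through it. However, the middle spaces of \(f\) and of its approximations all embed naturally in the Banach space \(C(X)\). There the approximations converge to an integral metric current in the sense of Ambrosio and Kirchheim \cite{AK}. The isoperimetric inequality shows that no homology is lost, and the limit lies in the middle space of \(f\).

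As regards \((\rm i)\), Theorem \ref{thm:repr} states that for \(k\geq3\) and \emph{every} continuous map on a closed oriented manifold, \(\Leb(f)\) is the minimum of a homological Plateau problem in the middle space. To pass from currents back to maps we localise a theorem of White \cite{White}. Ivanov \cite{Ivanov} used cancellation of a similar kind to study volumes under Gromov--Hausdorff convergence.

As regards \((\rm ii)\), the answer is negative. Theorem \ref{thm:codim1} gives counterexamples for all \(3\leq k<n\), so that \eqref{eq:IG} holds for all continuous maps exactly when \(k\leq2\) or \(k=n\). These examples use Walsh's dimension-raising monotone maps \cite{Walsh} and are far from injective. Theorem \ref{thm:torus} shows that injectivity does not help: for \(k\geq3\) there is a topological embedding \(f\colon\T^k\to\R^{4k+2}\) with
\[
0<\Leb(f)<\infty,\qquad\Leb(p\circ f)=0\quad\text{ for every linear }p\colon\R^{4k+2}\to\R^k.
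\]
In particular, Cesari's inequality, which bounds the area of a surface by the sum of the areas of its coordinate projections, has no unconditional analogue in these dimensions.

We close with two applications. The first concerns Chogoshvili's claim \cite{Chog} that every \(k\)-dimensional compact subset of \(\R^n\) has a stable intersection with some affine \((n-k)\)-plane. Counterexamples for planes in coordinate directions are due to Sternfeld \cite{Sternfeld}, see also \cite{AD}, and a two-dimensional counterexample for all planes is due to Dranishnikov \cite{Dran}. On the other hand, the claim is true for \(2\)-cells \cite{DLR}. Corollary \ref{cor:chog} shows that it is false for \(k\)-cells for every \(k\geq3\).

The second concerns metric manifolds. Basso, Marti and Wenger \cite{BMW} proved that a closed oriented metric \(k\)-manifold of finite Hausdorff \(k\)-measure supports a non-zero integral \(k\)-cycle if it is linearly locally contractible, or if \(k=2\). See \cite{MS,Marti} for further developments. These works leave open whether finite measure alone suffices for \(k\geq3\). Theorem \ref{thm:sphere} shows that it does not.

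\subsubsection*{Structure of the paper} Section \ref{sec:reminder} fixes the notation and states the results that we quote. The representation theorem is proved in Section \ref{sec:repr}. Sections \ref{sec:codim1} and \ref{sec:torus} contain the two counterexamples to \eqref{eq:IG}, and can be read independently of each other. The applications are in Section \ref{sec:appl}.

\section{Reminder on Lebesgue area and currents}\label{sec:reminder}
Throughout, \(X\) is a closed, connected, oriented, smooth manifold of dimension \(k\geq3\), with an auxiliary Riemannian metric. We write \(\|\cdot\|\) for the uniform norm of a map, and PL for piecewise linear.

\subsection{Lebesgue area and the middle space}
The area of a Lipschitz map \(g\colon X\to\R^n\) is the integral \(\A(g)\) of its \(k\)-dimensional Jacobian \(Jg\). The \textbf{Lebesgue area} of a continuous map \(f\colon X\to\R^n\) is
\[
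\Leb(f)\coloneqq\inf\Big\{\liminf_{i\to\infty}\A(g_i)\;\Big|\;g_i\text{ Lipschitz},\ \|g_i-f\|\to0\Big\}.
\]
By mollification and interpolation, smooth or PL approximations give the same value. The functional \(\Leb\) is lower semicontinuous under uniform convergence, and \(\Leb(\varphi\circ f)\leq{\rm Lip}(\varphi)^k\,\Leb(f)\).

\begin{remark}\label{rmk:double}{\rm
The same definition applies to compact manifolds with boundary. If \(\tilde f\) is the symmetric extension of \(f\) to the double of the manifold, then \(\Leb(\tilde f)=2\Leb(f)\), as one sees by doubling and by restricting the approximations. Thus nothing is lost by considering closed manifolds.
\fr}\end{remark}

Consider the continuous pseudo-distance
\[
\sfd_f(x,x')\coloneqq\inf\big\{{\rm diam}\,f(\gamma)\;\big|\;\gamma\text{ is a path in }X\text{ from }x\text{ to }x'\big\}.
\]
It vanishes precisely when \(x\) and \(x'\) lie in the same component of a fibre of \(f\). The associated compact metric space \((Y_f,\sfd_f)\) is the \textbf{middle space} of \(f\). We have \(f=\ell_f\circ m_f\), where \(m_f\colon X\to Y_f\) is the quotient map and \(\ell_f\colon Y_f\to\R^n\) is \(1\)-Lipschitz.

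The map \(f\) is \textbf{light} if its fibres are totally disconnected, in which case \(m_f\) is a homeomorphism. It is \textbf{monotone} if its non-empty fibres are connected. By compactness, if \(f\) is monotone then for every \(\eps>0\) there is \(\delta>0\) such that
\begin{equation}\label{eq:almost_mono}
|f(x)-f(x')|<\delta\quad\Longrightarrow\quad\sfd_f(x,x')<\eps.
\end{equation}

\subsection{Metric currents and homology}
We denote by \(\mathscr I_k(Y)\) the group of integral \(k\)-currents in a complete metric space \(Y\), by \(\M\) the mass and by \(\|T\|\) the mass measure of a current \(T\), see \cite{AK}. A \textbf{cycle} is a current with zero boundary. In \(\R^N\), the compactly supported integral currents and their masses are those of Federer and Fleming. If \(Y\) is a closed subset of a Banach space, then \(\mathscr I_k(Y)\) is identified, with equality of masses, with the group of integral currents in that space which are supported in \(Y\), see \cite[Section 2.5]{BDP}.

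\begin{definition}[Fundamental cycle]\label{def:fund}
Let \(\Psi\colon X\to\R^N\) be continuous. An integral \(k\)-cycle \(S\) supported in \(\Psi(X)\) \textbf{carries} \(\Psi\) if the following holds for every open set \(U\supseteq\Psi(X)\): for one, hence every, Lipschitz map \(g\) homotopic to \(\Psi\) in \(U\), the cycle \(S-g_\#\cur X\) bounds an integral current with compact support in \(U\).

A cycle \(T\in\mathscr I_k(Y_f)\) is a \textbf{fundamental cycle} of \(f\) if \(\varphi_\#T\) carries \(\varphi\circ m_f\) for every \(N\) and every Lipschitz map \(\varphi\colon Y_f\to\R^N\).
\end{definition}

This expresses that \(T\) represents the image of \([X]\) in the \v Cech homology of \(Y_f\). We shall use only the definition as stated. Fundamental cycles will be produced by the next lemma, whose ingredients are those of the compactness argument in \cite[Section 3]{BDP}.

\begin{lemma}[No homology is lost in the limit]\label{lem:limit}
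Let \(V\) be a separable Banach space, and let \(G_i\colon X\to V\) be Lipschitz maps converging uniformly to \(G\). Suppose that the cycles \(T_i\coloneqq(G_i)_\#\cur X\) have bounded masses. Then a subsequence converges weakly to an integral cycle \(T\) supported in \(G(X)\), and \(\varphi_\#T\) carries \(\varphi\circ G\) for every Lipschitz map \(\varphi\colon V\to\R^N\).
\end{lemma}
\begin{proof}
The set \(G(X)\cup\bigcup_iG_i(X)\) is compact. Hence the compactness and closure theorems \cite[Theorems 5.2 and 8.5]{AK} give an integral limit cycle \(T\) along a subsequence. It is supported in \(G(X)\), by lower semicontinuity of the mass on open sets.

In a Banach space, a weakly convergent sequence of integral cycles with bounded masses converges in the flat norm \cite{Wenger2}. Thus \(T_i-T=R_i+\partial S_i\), where \(R_i,S_i\) are integral and their masses tend to zero. Each \(R_i\) is a cycle, so by the isoperimetric inequality \cite{Wenger1} it has a filling of mass at most \(c_k\M(R_i)^{(k+1)/k}\). Therefore \(T_i-T\) has fillings with masses tending to zero.

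Now fix \(\varphi\) and an open set \(U\supseteq\varphi(G(X))\). Let \(S_i'\) be a mass-minimising integral filling of \(\varphi_\#(T_i-T)\) in \(\R^N\). Then \(\M(S_i')\to0\). By the monotonicity formula, \(\spt(S_i')\) lies within distance \(c_k\M(S_i')^{1/(k+1)}\) of \(\spt(\partial S_i')\). For large \(i\) it is therefore a compact subset of \(U\), and \(\varphi\circ G_i\) is homotopic to \(\varphi\circ G\) in \(U\).
\end{proof}

\subsection{Stable values}
Let \(q\colon X\to\R^k\) be continuous. A point \(y\in\R^k\) is an \textbf{unstable value} of \(q\) if \(q\) is a uniform limit of continuous maps omitting \(y\). Otherwise it is \textbf{stable}. If \(E\) is a relatively open and closed subset of \(q^{-1}(y)\), we write \(\deg(q,E)\) for the Brouwer degree of \(q\) at \(y\) on a small neighbourhood of \(E\). The following facts are classical.

\begin{lemma}\label{lem:stable}
Let \(q\colon X\to\R^k\) be continuous.
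\begin{itemize}
\item[\((\rm i)\)] If \(\deg(q,E)=0\) for every relatively open and closed \(E\subseteq q^{-1}(y)\), then \(y\) is unstable.
\item[\((\rm ii)\)] If \(q\) has no stable values, then \(\Leb(q)=0\).
\end{itemize}
\end{lemma}
\begin{proof}
\((\rm i)\) Let \(B\) be a small open ball centred at \(y\). Only finitely many components \(W\) of \(q^{-1}(B)\) meet \(q^{-1}(y)\). If \(W=X\), replace \(q\) by a constant in \(B\setminus\{y\}\). Otherwise choose a compact connected smooth domain \(W'\subseteq W\) whose interior contains \(W\cap q^{-1}(y)\). The map \(q\colon\partial W'\to B\setminus\{y\}\) has total degree zero, so by Hopf's theorem it extends to a map \(W'\to B\setminus\{y\}\). Doing this in each \(W\) changes \(q\) by at most \({\rm diam}\,B\).

\((\rm ii)\) Take a fine cubical grid in \(\R^k\). For each of the finitely many centres \(y\) of cubes meeting \(q(X)\), choose \(q_y\) omitting \(y\). Choose also cut-off functions \(\chi_y\) with disjoint supports and with \(\chi_y=1\) near \(y\). If the maps \(q_y\) are close enough to \(q\), then \(q+\sum_y(\chi_y\circ q)(q_y-q)\) omits all the centres. Approximate it by a Lipschitz map and project radially to the \((k-1)\)-skeleton. The result is close to \(q\) and has area zero.
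\end{proof}

\subsection{Three theorems on mappings}
The first two of the following results are false for \(k=2\).

\begin{theorem}[White \cite{White}]\label{thm:white}
Let \(B\) be a smooth closed ball of dimension \(k\geq3\), and let \(g\colon B\to\R^N\) be Lipschitz. The infimum of the areas of the Lipschitz maps \(B\to\R^N\) which agree with \(g\) on \(\partial B\) equals the least mass of an integral current with boundary \(g_\#\cur{\partial B}\). In particular, it is at most \(\M(g_\#\cur B)\).
\end{theorem}

\begin{theorem}[Walsh \cite{Walsh}]\label{thm:walsh}
Consider a continuous map from a compact connected PL manifold of dimension \(k\geq3\) to a compact connected polyhedron. If it is surjective on fundamental groups, then it is homotopic to a monotone surjection.
\end{theorem}

\begin{theorem}[Bing--Kister \cite{BK}]\label{thm:BK}
Let \(K\) be a compact polyhedron of dimension \(k\), let \(n\geq2k+2\), and let \(e_0,e_1\colon K\to\R^n\) be PL embeddings with \(\|e_0-e_1\|<\eps\). Then there is a PL homeomorphism \(\psi\) of \(\R^n\) with \(\psi\circ e_0=e_1\) which moves every point by less than \(\eps\).
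\end{theorem}

\section{Representation of the Lebesgue area}\label{sec:repr}
In this section we identify \(\Leb(f)\) with the least mass of a fundamental cycle. The main step is to convert a cycle into a map without losing uniform control. This is possible when points with nearby images can be joined by paths with small images.

\begin{proposition}[From cycles to maps]\label{prop:cancel}
Let \(\Psi\colon X\to\R^N\) be continuous and let \(0<\delta\leq\eps\). Suppose that \(\sfd_\Psi(x,x')<\eps\) whenever \(|\Psi(x)-\Psi(x')|<\delta\). If \(S\) carries \(\Psi\), then there is a Lipschitz map \(g\colon X\to\R^N\) such that
\[
\|g-\Psi\|\leq5\eps,\qquad\A(g)\leq\M(S)+\eps.
\]
\end{proposition}
\begin{proof}
Set \(\rho\coloneqq\delta/10\), and let \(U\) be the open \(\rho\)-neighbourhood of \(\Psi(X)\).

\step1{Insertion of small spheres}
Choose a Lipschitz map \(g_0\) with \(\|g_0-\Psi\|<\rho\). Then \(S-(g_0)_\#\cur X=\partial R\) for an integral current \(R\) with compact support in \(U\). By the approximation theorem \cite[4.2.20]{FedBook} and subdivision, there are finitely many Lipschitz simplices \(s_j\colon\Delta^{k+1}\to U\), with images of diameter less than \(\rho\), such that
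\[
\M\Big(\partial R-\sum\nolimits_j(s_j)_\#\cur{\partial\Delta^{k+1}}\Big)<\eps/2.
\]
Choose distinct points \(x_j\in X\) such that \(\Psi(x_j)\) is at distance less than \(\rho\) from the image of \(s_j\). Around them choose disjoint balls on which \(\Psi\) and \(g_0\) oscillate by less than \(\rho\).

In the \(j\)-th ball, reparametrise \(g_0\) so that it equals \(g_0(x_j)\) on a smaller concentric ball. This does not change the pushforward of \(\cur X\). On an outer annulus of the smaller ball, let the map run along a segment from \(g_0(x_j)\) to the image of a vertex of \(\Delta^{k+1}\). On the remaining ball use \(s_j\), preceded by a Lipschitz map of degree one onto \(\partial\Delta^{k+1}\) which sends the boundary to that vertex. We obtain a Lipschitz map \(g_1\) with
\begin{equation}\label{eq:g1}
\|g_1-\Psi\|\leq3\rho,\qquad\M\big((g_1)_\#\cur X\big)<\M(S)+\eps/2.
\end{equation}

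\step2{Grouping the sheets}
Partition \(g_1(X)\) into finitely many Borel sets \(Q_\alpha\) of diameter less than \(\rho\), and put \(O_\alpha\coloneqq g_1^{-1}(Q_\alpha)\). We ignore the indices for which \(O_\alpha\) is negligible. Since \((g_1)_\#\cur{O_\alpha}=\big((g_1)_\#\cur X\big)\llcorner Q_\alpha\), we have
\begin{equation}\label{eq:split}
\sum\nolimits_\alpha\M\big((g_1)_\#\cur{O_\alpha}\big)=\M\big((g_1)_\#\cur X\big).
\end{equation}
Fix \(z_\alpha\in O_\alpha\). As \({\rm diam}\,\Psi(O_\alpha)\leq7\rho<\delta\), every point of \(O_\alpha\) is joined to \(z_\alpha\) by a path along which \(|\Psi-\Psi(z_\alpha)|<\eps\).

We claim that for every \(\kappa>0\) there are pairwise disjoint, smoothly embedded closed balls \(B_\alpha\subseteq X\) such that
\begin{equation}\label{eq:balls}
|\Psi-\Psi(z_\alpha)|<2\eps\ \text{ on }B_\alpha,\qquad\sum\nolimits_\alpha{\rm vol}(B_\alpha\triangle O_\alpha)<\kappa.
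\end{equation}
Indeed, by Vitali's theorem we can approximate each \(O_\alpha\) in measure by a finite union of closed geodesic balls meeting \(O_\alpha\). All these balls, for all indices together, can be taken pairwise disjoint and as small as we like. Join the balls belonging to \(\alpha\) in a chain, using arcs along which \(|\Psi-\Psi(z_\alpha)|<\eps\). Divert the arcs around the balls that they cross; if the balls are small enough, we still have \(|\Psi-\Psi(z_\alpha)|<2\eps\) along them. Since \(k\geq3\), general position makes all the arcs embedded and pairwise disjoint. Thin regular neighbourhoods of the chains satisfy \eqref{eq:balls}.

\step3{Cancellation}
Apply Theorem \ref{thm:white} in each \(B_\alpha\), with errors adding up to less than \(\kappa\), and keep \(g_1\) outside these balls. On \(B_\alpha\), compose the new map with the nearest point projection onto the closed ball of radius \(3\eps\) about \(\Psi(z_\alpha)\). This does not change the boundary values and does not increase the area. The resulting Lipschitz map \(g\) satisfies \(\|g-\Psi\|\leq5\eps\). The complement of \(\bigcup_\alpha B_\alpha\) has volume less than \(\kappa\), so \eqref{eq:split} and \eqref{eq:balls} give
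\[
\A(g)\leq\sum\nolimits_\alpha\M\big((g_1)_\#\cur{B_\alpha}\big)+\kappa+\kappa\,{\rm Lip}(g_1)^k
\leq\M\big((g_1)_\#\cur X\big)+\kappa+2\kappa\,{\rm Lip}(g_1)^k.
\]
By \eqref{eq:g1}, it suffices to take \(\kappa\) small.
\end{proof}

\begin{theorem}[Representation of the Lebesgue area]\label{thm:repr}
Let \(k\geq3\) and let \(f\colon X\to\R^n\) be continuous. Then \(\Leb(f)\) is finite if and only if \(f\) has a fundamental cycle, and in this case
\[
\Leb(f)=\min\big\{\M(T)\;\big|\;T\in\mathscr I_k(Y_f)\text{ is a fundamental cycle of }f\big\}.
\]
\end{theorem}
\begin{proof}
The first two steps produce a fundamental cycle of mass at most \(\Leb(f)\), and the third gives the opposite inequality.

\step1{A common Banach space}
For a continuous map \(g\colon X\to\R^n\), define \(K_g\colon X\to C(X)\) by \(K_g(x)\coloneqq\sfd_g(x,\cdot)\). Then
\[
\|K_g(x)-K_g(x')\|=\sfd_g(x,x'),\qquad\|K_g(x)-K_f(x)\|\leq2\|g-f\|.
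\]
We may thus identify \(Y_f\) with \(K_f(X)\), and \(m_f\) with \(K_f\).

Suppose that \(g\) is Lipschitz. Then so is \(K_g\). Let \(\pi_1,\dots,\pi_k\) be \(1\)-Lipschitz functions on \(C(X)\), and put \(u_j\coloneqq\pi_j\circ K_g\). If \(g\) is differentiable at \(x\), then \(\sfd_g(x,\exp_x(tv))\leq t|\d g_x(v)|+o(t)\) as \(t\downarrow0\). Hence at almost every point \(|\d u_j(v)|\leq|\d g(v)|\) for all \(v\) and \(j\). Hadamard's inequality gives \(|\d u_1\wedge\dots\wedge\d u_k|\leq Jg\) almost everywhere. By the definition of mass,
\begin{equation}\label{eq:mass_area}
\M\big((K_g)_\#\cur X\big)\leq\A(g).
\end{equation}

\step2{From maps to cycles}
Assume that \(\Leb(f)<\infty\), and choose Lipschitz maps \(g_i\to f\) with \(\A(g_i)\to\Leb(f)\). By \eqref{eq:mass_area}, Lemma \ref{lem:limit} applies to \(K_{g_i}\to K_f\). The limit cycle \(T\) satisfies \(\M(T)\leq\Leb(f)\). It is supported in \(Y_f\), so we can regard it as an element of \(\mathscr I_k(Y_f)\). Every Lipschitz map \(Y_f\to\R^N\) has a Lipschitz extension to \(C(X)\), and therefore \(T\) is a fundamental cycle.

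\step3{The opposite inequality}
Let \(T\) be any fundamental cycle and let \(\eps\in(0,1)\). Choose an \(\eps\)-net \(a_1,\dots,a_r\) in \(Y_f\). For \(t\in(0,1)\) small enough, the map
\[
\varphi\coloneqq\big(\ell_f,\,t\,\sfd_f(\cdot,a_1),\dots,t\,\sfd_f(\cdot,a_r)\big)\colon Y_f\to\R^{n+r}
\]
is \((1+\eps)\)-Lipschitz. Put \(\Psi\coloneqq\varphi\circ m_f\). If \(|\Psi(x)-\Psi(x')|<t\eps\), then \(\sfd_f(x,x')<3\eps\), so \(x\) and \(x'\) are joined by a path \(\gamma\) with \({\rm diam}\,f(\gamma)<3\eps\). By considering subpaths we see that \({\rm diam}\,m_f(\gamma)<3\eps\), whence \(\sfd_\Psi(x,x')<6\eps\).

Apply Proposition \ref{prop:cancel} to \(\Psi\) and \(\varphi_\#T\), and project the resulting map to \(\R^n\). We obtain a Lipschitz map within \(30\eps\) of \(f\), with area at most \((1+\eps)^k\M(T)+6\eps\). Letting \(\eps\to0\) gives \(\Leb(f)\leq\M(T)\).
\end{proof}

\begin{corollary}\label{cor:light_mono}
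Let \(f\colon X\to\R^n\) be continuous.
\begin{itemize}
\item[\((\rm i)\)] If \(f\) is light, then \(\Leb(f)>0\).
\item[\((\rm ii)\)] Suppose that \(f\) is monotone, and let \(\sigma\) be a Lipschitz map homotopic to \(f\) within \(f(X)\). Then \(\Leb(p\circ f)\leq\A(p\circ\sigma)\) for every linear map \(p\) from \(\R^n\) to a Euclidean space. In particular, \(\Leb(f)\leq\A(\sigma)\).
\end{itemize}
\end{corollary}
\begin{proof}
\((\rm i)\) Let \(e\colon X\to\R^N\) be a smooth embedding. As \(m_f\) is a homeomorphism, there is a Lipschitz map \(\varphi\) such that \(\varphi\circ m_f\) is homotopic to \(e\) in a tubular neighbourhood of \(e(X)\). Hence \(0\) is not a fundamental cycle, and the claim follows because the minimum in Theorem \ref{thm:repr} is attained.

\((\rm ii)\) For \(t>0\) the map \(\Psi\coloneqq(p\circ f,tf)\) is monotone, and it is carried by \((p\circ\sigma,t\sigma)_\#\cur X\). By \eqref{eq:almost_mono} and Proposition \ref{prop:cancel}, we have \(\Leb(p\circ f)\leq\Leb(\Psi)\leq\A\big((p\circ\sigma,t\sigma)\big)\). Let \(t\to0\).
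\end{proof}

\begin{remark}{\rm
Under \eqref{eq:hyp}, Federer's current-valued measure is determined by \(f\), and no minimisation is needed. In general it cannot be avoided. If \(f\) is a monotone map onto a cube of dimension \(n>k\), as provided by Theorem \ref{thm:walsh}, then \(Y_f\) is that cube and every integral \(k\)-cycle in it is fundamental.
\fr}\end{remark}

\section{Failure of the integral-geometric formula}\label{sec:codim1}
Fatou's lemma gives \(\IG(f)\leq\Leb(f)\) for every \(f\). The results of Section \ref{sec:repr} indicate how the inequality can be strict: each projection may use a different cycle, whereas \(f\) has to use a single one.

\begin{theorem}\label{thm:codim1}
For all \(3\leq k<n\) there is a continuous map \(f\colon\mathbb S^k\to\R^n\) with \(\IG(f)<\Leb(f)<\infty\).
\end{theorem}
\begin{proof}
Consider a smooth sphere of revolution
\[
\Sigma=\big\{(s,z)\in[-1,1]\times\R^k\;\big|\;|z|=R(s)\big\}\subseteq\R^{k+1}\subseteq\R^n
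\]
with positive mean curvature, such that \(R\) has a non-degenerate local minimum at \(s=0\). A \(C^2\)-small perturbation of a smoothly capped cylinder has these properties. Let \(\sigma\colon\mathbb S^k\to\Sigma\) be a diffeomorphism, and let \(Y\subseteq\R^{k+1}\) be a thin closed collar on the outer side of \(\Sigma\). Theorem \ref{thm:walsh} gives a monotone surjection \(f\colon\mathbb S^k\to Y\) homotopic to \(\sigma\).

\step1{The area of \(f\)}
By Corollary \ref{cor:light_mono}, \(\Leb(f)\leq\A(\sigma)\). Let \(\Pi\) be the nearest point projection onto \(\Sigma\) in \(\R^{k+1}\), and let \(\kappa_1,\dots,\kappa_k\) be the principal curvatures. At signed distance \(t\) from \(\Sigma\), the Jacobian of \(\Pi\) along any \(k\)-plane is at most \(\prod_i(1+t\kappa_i)^{-1}\). Since \(\sum_i\kappa_i>0\) and the collar is thin, this is at most \(1\) on \(Y\).

Let \(g_i\to f\) be Lipschitz maps. After projecting, we may assume that they take values in \(\R^{k+1}\). For large \(i\) the map \(\Pi\circ g_i\) is homotopic to \(\sigma\), hence onto \(\Sigma\). It follows that \(\A(\sigma)\leq(1+o(1))\A(g_i)\). Thus \(\Leb(f)=\A(\sigma)\).

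\step2{The areas of the projections}
By Corollary \ref{cor:light_mono}, \(\Leb(p\circ f)\leq\A(p\circ\sigma)\) for every \(p\). For the projection \(p_0\) onto the \(z\)-coordinates, \(\A(p_0\circ\sigma)\) is the total variation of \(R^k\) times the volume of the unit \(k\)-ball. Near \(s=0\) replace \(R\) by \(\max\{R,c\}\), with \(c\) slightly larger than \(R(0)\). This gives a Lipschitz map \(\sigma'\), homotopic to \(\sigma\) in \(Y\), with \(\A(p_0\circ\sigma')<\A(p_0\circ\sigma)\). By continuity and Corollary \ref{cor:light_mono},
\[
\Leb(p\circ f)\leq\A(p\circ\sigma')<\A(p\circ\sigma)\quad\text{ for all }p\text{ near }p_0.
\]
Integrating over \(p\), we conclude that \(\IG(f)<\A(\sigma)=\Leb(f)\).
\end{proof}

\section{An embedded torus with null projections}\label{sec:torus}
We now show that the projections can lose all of the area, even if the map is injective.

\begin{theorem}[Null projections]\label{thm:torus}
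Let \(k\geq3\) and \(n\geq4k+2\). There is a topological embedding \(f\colon\T^k\to\R^n\) with \(0<\Leb(f)<\infty\) such that, for every linear map \(p\colon\R^n\to\R^k\), the map \(p\circ f\) has no stable values and \(\Leb(p\circ f)=0\).
\end{theorem}

We do not claim that the bound on \(n\) is optimal. It suffices to treat \(n=4k+2\), which we fix for this section, together with \(X=\T^k=\R^k/\mathbb Z^k\). The embedding will be a limit of monotone maps with shrinking fibres. At each stage we shall have to remove a polyhedron of codimension two without disconnecting any fibre of any projection. For this reason we first bend those fibres.

\begin{lemma}[Curved leaves]\label{lem:leaves}
There are an open ball \(\Omega\subseteq\R^n\) and a polynomial map \(\Phi\colon\R^n\to\R^n\), which is a diffeomorphism of \(\Omega\) onto its image, with the following property. For every orthogonal projection \(p\colon\R^n\to\R^k\) and every \(y\in\R^k\), the \textbf{leaf}
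\[
\Lambda_{p,y}\coloneqq\{x\in\Omega\;|\;p(\Phi(x))=y\}
\]
meets every affine subspace of codimension two in a set of dimension at most \(n-k-2\).
\end{lemma}
\begin{proof}
The quadratic forms on \(\R^n\) of rank at most \(2k+2\) form an algebraic cone of codimension \(k(2k+1)\geq n\). A generic \(n\)-dimensional space of forms meets this cone only at \(0\). Hence there is a quadratic map \(Q\colon\R^n\to\R^n\) such that every non-trivial linear combination of its components has rank at least \(2k+3\). Put \(\Phi\coloneqq{\rm id}+Q\), and let \(\Omega\) be a small ball about the origin.

Write the affine subspace as a level set of a linear surjection \(a\colon\R^n\to\R^2\). Where \((p\circ\Phi,a)\) is a submersion, the intersection is a manifold of dimension \(n-k-2\). Every other point \(x\) solves
\[
\nabla\big(\xi\cdot(p\circ\Phi)+\zeta\cdot a\big)(x)=0
\]
for some unit vector \((\xi,\zeta)\in\R^k\times\R^2\), and necessarily \(\xi\neq0\). For fixed \((\xi,\zeta)\) this is an affine system of rank at least \(2k+3\). The set of all such points is therefore semialgebraic, of dimension at most \((n-2k-3)+(k+1)=n-k-2\).
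\end{proof}

Let \(U\subseteq\Omega\) be open, let \(\sigma\colon X\to U\) be continuous, and let \(C\) be a component of \(U\cap\Lambda_{p,y}\). Then \(C\) is a cooriented submanifold of codimension \(k\), closed in \(U\). The integer \(\deg\big(p\circ\Phi\circ\sigma,\sigma^{-1}(C)\big)\) is the intersection number of \(\sigma\) with \(C\), so it depends only on the homotopy class of \(\sigma\) in \(U\).

\begin{definition}[Balanced map]
We say that \(\sigma\) is \textbf{balanced in} \(U\) if these intersection numbers vanish for all leaves and all components. We denote by \(\G\) the set of monotone maps \(\mu\colon X\to\Omega\) which are balanced in every open set \(U\) with \(\mu(X)\subseteq U\subseteq\Omega\).
\end{definition}

\begin{lemma}\label{lem:balanced}
Suppose that \(\sigma\) is balanced in \(U\). Then it is also balanced
\begin{itemize}
\item[\((\rm i)\)] in every open subset of \(\Omega\) containing \(U\);
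\item[\((\rm ii)\)] in \(U\setminus Z\), for every compact polyhedron \(Z\) of dimension at most \(n-2\) disjoint from \(\sigma(X)\);
\item[\((\rm iii)\)] in some open set \(U'\Subset U\) containing \(\sigma(X)\).
\end{itemize}
\end{lemma}
\begin{proof}
Item \((\rm i)\) follows from additivity of the degree. For \((\rm ii)\), a component \(C\) is a connected \((n-k)\)-manifold, and by Lemma \ref{lem:leaves} its closed subset \(C\cap Z\) has dimension at most \(n-k-2\). Hence \(C\setminus Z\) is connected, and it has the same preimage under \(\sigma\) as \(C\).

For \((\rm iii)\), fix \((p,y)\). Only finitely many components \(C_1,\dots,C_r\) of \(U\cap\Lambda_{p,y}\) meet \(\sigma(X)\). Choose connected relatively open sets \(C_i'\Subset C_i\) containing \(\sigma(X)\cap C_i\), and thin, pairwise disjoint, normal tubes \(V_i\Subset U\) over them. Let \((p',y')\) be close enough to \((p,y)\). By the implicit function theorem \(V_i\cap\Lambda_{p',y'}\) is a graph over \(C_i'\), and so it is connected. Moreover \(\sigma(X)\cap\Lambda_{p',y'}\subseteq\bigcup_iV_i\), and the degree of \(p'\circ\Phi\circ\sigma\) at \(y'\) on \(\sigma^{-1}(V_i)\) is still zero. Thus, in any open set containing \(\sigma(X)\cup\bigcup_iV_i\), the intersection numbers vanish for all leaves with parameters near \((p,y)\). The parameters of the leaves meeting \(\sigma(X)\) form a compact set, so finitely many such families of tubes suffice.
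\end{proof}

\begin{lemma}\label{lem:G_unstable}
If \(\mu\in\G\), then \(p\circ\Phi\circ\mu\) has no stable values for any orthogonal projection \(p\colon\R^n\to\R^k\).
\end{lemma}
\begin{proof}
Put \(q\coloneqq p\circ\Phi\circ\mu\), and write \(q^{-1}(y)\) as a disjoint union of compact sets \(E\) and \(E'\). Since \(\mu\) is monotone, \(\mu(E)\) and \(\mu(E')\) are disjoint. Let \(O\) and \(O'\) be disjoint open neighbourhoods of them. Then \(U\coloneqq\Omega\setminus\big(\Lambda_{p,y}\setminus(O\cup O')\big)\) is an open neighbourhood of \(\mu(X)\), and every component of \(U\cap\Lambda_{p,y}\) lies in \(O\) or in \(O'\). Summing over those in \(O\) gives \(\deg(q,E)=0\). We conclude by Lemma \ref{lem:stable}.
\end{proof}

The heart of the construction is the following statement. Its fourth step uses Stallings' device \cite{Stallings} of stretching a neighbourhood of a skeleton towards the dual skeleton.

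\begin{proposition}[Shrinking the fibres]\label{prop:shrink}
Let \(\mu\in\G\) with \(\Leb(\mu)<\infty\), and let \(\eps>0\). Then there is \(\mu'\in\G\), all of whose fibres have diameter less than \(\eps\), such that \(\|\mu'-\mu\|<\eps\) and \(\Leb(\mu')\leq\Leb(\mu)+\eps\).
\end{proposition}
\begin{proof}
Choose \(\eta\in(0,\eps/9)\) so that the \(9\eta\)-neighbourhood of \(\mu(X)\) lies in \(\Omega\). By \eqref{eq:almost_mono} there is \(\delta\in(0,\eta)\) such that
\begin{equation}\label{eq:lift}
|\mu(x)-\mu(x')|<3\delta\quad\Longrightarrow\quad\sfd_\mu(x,x')<\eta.
\end{equation}
Let \(U\) be the open \(\delta\)-neighbourhood of \(\mu(X)\), and put \(D\coloneqq[-1,1]^{n-k}\).

\step1{An embedded approximation}
By the definition of \(\Leb\) and general position, there is a PL embedding \(\sigma\colon X\to\R^n\) with
\[
\|\sigma-\mu\|<\delta,\qquad\A(\sigma)\leq\Leb(\mu)+\eps.
\]
It is homotopic to \(\mu\) in \(U\), hence balanced in \(U\). By Lemma \ref{lem:balanced} it is balanced in some \(U'\Subset U\). Choose a compact polyhedron \(P\) with \(U'\subseteq P\subseteq U\). Triangulate a cube containing \(\Omega\), with mesh less than \(\delta\), so that \(P\) and \(\sigma(X)\) are subcomplexes. Let \(K\) be the union of \(\sigma(X)\) and the \(1\)-skeleton of \(P\).

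\step2{Lifting \(K\) to the torus}
We define a PL map \(\rho\colon K\to X\). On \(\sigma(X)\) put \(\rho\coloneqq\sigma^{-1}\). For every other vertex \(v\) of \(K\), choose \(\rho(v)\) with \(|\mu(\rho(v))-v|<\delta\). Note that this inequality also holds on \(\sigma(X)\). By \eqref{eq:lift}, we can extend \(\rho\) over each remaining edge by a PL path whose image under \(\mu\) has diameter less than \(\eta\). Consequently
\[
\rho\circ\sigma={\rm id}_X,\qquad|\sigma(\rho(z))-z|<4\eta\quad\text{ for every }z\in K.
\]

\step3{A tube containing \(K\)}
The standard torus in \(\R^{k+1}\subseteq\R^n\) has a PL product neighbourhood. By Theorem \ref{thm:BK}, so does \(\sigma(X)\). After shrinking the fibres, we get a PL embedding \(h_0\colon X\times D\to\R^n\) with \(|h_0(x,t)-\sigma(x)|<\eta\) for all \((x,t)\).

Since \(n-k\geq2k+1\), there is a PL embedding \(\iota\colon K\to{\rm int}\,D\). Then \(h_0\circ(\rho,\iota)\colon K\to\R^n\) is a PL embedding at distance less than \(5\eta\) from the inclusion. Theorem \ref{thm:BK} gives a PL homeomorphism \(\psi\), moving points by less than \(5\eta\), such that \(h_1\coloneqq\psi\circ h_0\) satisfies
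\begin{equation}\label{eq:contains}
h_1\big(\rho(z),\iota(z)\big)=z\quad\text{ for every }z\in K.
\end{equation}
In particular, the open set \(h_1(X\times{\rm int}\,D)\) contains \(K\).

\step4{Stretching the tube}
Let \(\chi\) be the function which is affine on each simplex of the barycentric subdivision, equals \(0\) at its vertices in \(K\), and equals \(1\) at all its other vertices. Then \(K=\{\chi=0\}\). The vertices of \(Z\coloneqq P\cap\{\chi=1\}\) are barycentres of simplices of dimension at least two, so \(\dim Z\leq n-2\). By Lemma \ref{lem:balanced}, \(\sigma\) is balanced in \(U'\setminus Z\), and hence in some open set \(U''\Subset U'\setminus Z\). Choose \(0<a<b<1\) with
\[
\{\chi\leq a\}\subseteq h_1(X\times{\rm int}\,D),\qquad U''\subseteq\{\chi\leq b\}.
\]
Both sublevel sets are derived neighbourhoods of \(K\). The canonical isomorphism between the corresponding derived subdivisions, see \cite[Chapter 3]{RS}, is a PL homeomorphism \(\theta\) of the cube. It fixes \(K\), preserves each simplex, and maps \(\{\chi\leq a\}\) onto \(\{\chi\leq b\}\). Put \(h\coloneqq\theta\circ h_1\) and \(Y\coloneqq h(X\times D)\). Then
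\begin{equation}\label{eq:tube}
U''\subseteq Y\subseteq\Omega,\qquad|h(x,t)-\mu(x)|<8\eta\quad\text{ for every }(x,t)\in X\times D.
\end{equation}
Thus \(\sigma\) is balanced in every open neighbourhood of \(Y\) in \(\Omega\). Moreover \(\sigma=h\circ({\rm id},\iota\circ\sigma)\) by \eqref{eq:contains}, so \(\sigma\) is homotopic to \(h(\cdot,0)\) in \(Y\).

\step5{A monotone map onto the tube}
By Theorem \ref{thm:walsh}, the map \(x\mapsto(x,0)\) is homotopic to a monotone surjection \(\nu\colon X\to X\times D\). We can write \(\nu(x)=(x+\alpha(x),\beta(x))\) with continuous maps \(\alpha\colon X\to\R^k\) and \(\beta\colon X\to D\). For a positive integer \(j\), put
\[
\nu_j(x)\coloneqq\big(x+j^{-1}\alpha(jx),\,\beta(jx)\big).
\]
This is a lift of \(\nu\) under the covering \(x\mapsto jx\), and it commutes with the deck translations. The covering therefore maps \(\nu_j^{-1}(z,t)\) homeomorphically onto \(\nu^{-1}(jz,t)\). Hence \(\nu_j\) is a monotone surjection, and its fibres have diameter at most \(2\|\alpha\|/j\).

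Let \(\mu'\coloneqq h\circ\nu_j\) with \(j\) large. Its fibres have diameter less than \(\eps\), and \(\|\mu'-\mu\|<9\eta\) by \eqref{eq:tube} and uniform continuity of \(\mu\). It is monotone, has image \(Y\), and is homotopic to \(\sigma\) in \(Y\). It follows that \(\mu'\in\G\), and Corollary \ref{cor:light_mono} gives \(\Leb(\mu')\leq\A(\sigma)\leq\Leb(\mu)+\eps\).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:torus}]
By Theorem \ref{thm:walsh} there is a monotone map \(\mu_0\) from \(X\) onto a closed \(n\)-cube in \(\Omega\). It is homotopic to a constant within its image. Hence \(\mu_0\in\G\), and \(\Leb(\mu_0)=0\) by Corollary \ref{cor:light_mono}.

The continuous maps \(X\to\Omega\) whose fibres all have diameter less than \(2^{-j}\) form an open set \(\mathcal O_j\) in the uniform topology. Using Proposition \ref{prop:shrink}, choose inductively maps \(\mu_j\in\G\) with \(\Leb(\mu_j)\leq\Leb(\mu_{j-1})+2^{-j}\), and nested closed balls in \(C(X;\R^n)\) centred at them, contained in \(\mathcal O_j\) and with radii tending to zero. The uniform limit \(\mu\) belongs to every \(\mathcal O_j\), so it is an embedding into \(\Omega\). By lower semicontinuity, \(\Leb(\mu)\leq1\).

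Put \(f\coloneqq\Phi\circ\mu\). This is an embedding of finite Lebesgue area, and \(\Leb(f)>0\) by Corollary \ref{cor:light_mono}. Having no stable values is preserved under uniform limits. So, by Lemma \ref{lem:G_unstable}, \(p\circ f\) has no stable values when \(p\) is an orthogonal projection. Every linear map of rank \(k\) is such a projection followed by an isomorphism. If the rank is smaller, the image of \(p\circ f\) lies in a hyperplane, and a small translation moves it off any given point. Finally, \(\Leb(p\circ f)=0\) by Lemma \ref{lem:stable}.
\end{proof}

\section{Applications}\label{sec:appl}
We end with two problems outside area theory, one from dimension theory and one from analysis on metric spaces.

\subsection{Cells which can be removed from every plane}
A compact set \(K\subseteq\R^n\) is \textbf{removable} from a set \(V\) if the inclusion of \(K\) is a uniform limit of continuous maps \(K\to\R^n\setminus V\). Chogoshvili's claim was that no \(k\)-dimensional compact set is removable from all affine \((n-k)\)-planes.

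\begin{corollary}\label{cor:chog}
For \(k\geq3\) and \(n\geq4k+2\) there is a topological embedding of the closed \(k\)-ball in \(\R^n\), of finite positive Lebesgue area, whose image is removable from every affine \((n-k)\)-plane.
\end{corollary}
\begin{proof}
Let \(f\) be given by Theorem \ref{thm:torus}. Write the plane as \(p^{-1}(y)\) for an orthogonal projection \(p\), and choose maps \(q_i\to p\circ f\) omitting \(y\). The maps \(f+p^{\rm T}\circ(q_i-p\circ f)\) converge to \(f\) and miss the plane. Now restrict \(f\) to a smooth closed ball in \(\T^k\). The restriction has finite area. Its double is light, so the area is positive by Remark \ref{rmk:double} and Corollary \ref{cor:light_mono}.
\end{proof}

\subsection{Metric spheres without a fundamental cycle}
By Theorem \ref{thm:repr}, the existence of a fundamental cycle is governed by Lebesgue area. We show that for \(k\geq3\) Hausdorff measure does not control this quantity, even for embeddings. The reason is that Hausdorff measure does not see the multiplicity of a cycle; the relevance of higher local degrees for \(k\geq3\) is familiar from classical area theory. We start from a self-similar map of the kind used to violate Lusin's condition (N), compare \cite{MM}, and wind it around an axis which contains its singular set.

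\begin{theorem}\label{thm:sphere}
For every \(k\geq3\) there is a topological embedding \(F\colon\mathbb S^k\to\R^{2k+1}\), with image \(\Sigma\), having the following properties.
\begin{itemize}
\item[\((\rm i)\)] The length metric of \(\Sigma\) is finite and induces the Euclidean topology.
\item[\((\rm ii)\)] For both the Euclidean metric and the length metric, \(\Haus^k(\Sigma)<\infty\) and every metric \(k\)-cycle in \(\Sigma\) is zero.
\item[\((\rm iii)\)] \(\Leb(F)=\infty\).
\end{itemize}
\end{theorem}
\begin{proof}
Write \(\R^k=\mathbb C\times\R^{k-2}\), and call \(\{0\}\times\R^{k-2}\) the axis. Let \(Q\coloneqq[0,1]^k\), and put \(S_a(y)\coloneqq(y+a)/2\) for \(a\in\{0,1\}^k\).

\step1{A self-similar map}
Let \(B\) be a closed ball, centred on the axis and contained in \(\{|x|<1,\ x_k>0\}\). In its interior choose \(2^k\) disjoint closed balls \(s_a(B)\) centred on the axis, where the \(s_a\) are homotheties of a common ratio \(\lambda\in(0,1/2)\). Fix a Lipschitz map \(b\colon\partial B\to\partial Q\) of degree one.

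The polyhedron \(Q'\coloneqq\bigcup_aS_a(\partial Q)\) is homotopy equivalent to a wedge of \((k-1)\)-spheres, and \([b]=\sum_a[S_a\circ b]\) in \(H_{k-1}(Q')=\pi_{k-1}(Q')\). Hence there is a Lipschitz map
\[
v\colon B\setminus\bigcup\nolimits_a{\rm int}\,s_a(B)\to Q'
\]
with \(v=b\) and \(v\circ s_a=S_a\circ b\) on \(\partial B\). The rule \(v\circ s_a=S_a\circ v\) extends it to a continuous map \(B\to Q\). On the mirror image of \(B\) in \(\{x_k=0\}\), define \(v\) by reflection. The two boundary degrees cancel, so on the rest of \(\R^k\) we can extend \(v\) as a Lipschitz map into \(\partial Q\) which vanishes for \(|x|\geq1\).

We call the balls \(s_{a_1}\circ\dots\circ s_{a_m}(B)\) and their mirror images the balls of generation \(m\). They shrink to a Cantor set \(C\) contained in the axis. Outside \(C\), the map \(v\) is locally Lipschitz and has negligible image, so \(\det Dv=0\) almost everywhere. The region between generations \(m\) and \(m+1\) has volume \(O((2\lambda)^{km})\), and \(|Dv|=O((2\lambda)^{-m})\) there. Hence \(|Dv|^{k-1}\) is integrable.

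\step2{Winding}
For a positive integer \(d\), let \(w_d(re^{i\vartheta},y)\coloneqq(re^{id\vartheta},y)\) and \(v_d\coloneqq v\circ w_d\). The map \(w_d\) is Lipschitz and fixes the axis. It preserves Lebesgue measure and every ball centred on the axis. Thus \(v_d\) is continuous, it is locally Lipschitz outside \(C\), it has \(\det Dv_d=0\) almost everywhere, and \(|Dv_d|^{k-1}\) is integrable. Its restriction \(\partial B\to\partial Q\) has degree \(d\).

We need one estimate which is uniform in \(d\). On each half-hyperplane \(H\) bounded by the axis, \(w_d\) is an isometry. Take a ball of generation \(m\) and remove the interiors of those of generation \(m+1\). Since \(\dim H\geq2\), any two points of \(H\) in the remaining set are joined within that set and within \(H\) by a path of length \(O(\lambda^m)\). The image of such a path under \(v_d\) has length \(O(2^{-m})\). By concatenation, each point of a ball of generation \(m\) can be joined to a fixed point where the axis meets its boundary. We obtain a constant \(c\), independent of \(d\) and \(m\), such that any two points of such a ball are joined by a path \(\gamma\) in it with
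\begin{equation}\label{eq:paths}
{\rm length}(\gamma)+{\rm length}(v_d\circ\gamma)\leq c\,2^{-m}.
\end{equation}
In the same way, this holds in the closed unit ball with \(m=0\).

\step3{The sphere}
Identify \(\mathbb S^k\) with a smooth convex hypersurface \(X\subseteq\R^{k+1}\) containing a flat disc. In that disc choose disjoint closed balls with centres \(x_j\), converging to a point \(x_\infty\) outside all of them, and with radii \(\rho_j\leq2^{-j}\). Put \(d_j\coloneqq2^{jk}\), and define
\[
u(x)\coloneqq2^{-j}\,v_{d_j}\big((x-x_j)/\rho_j\big)\quad\text{ in the }j\text{-th ball},
\]
with \(u\coloneqq0\) elsewhere. Then \(u\colon X\to\R^k\) is continuous, and \(F(x)\coloneqq(x,u(x))\) is an embedding. Let \(B_j\) and \(C_j\) be the copies of \(B\) and \(C\) in the \(j\)-th ball. The set \(E\coloneqq\{x_\infty\}\cup\bigcup_jC_j\) is compact and totally disconnected, and \(F\) is locally bi-Lipschitz outside \(E\).

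The minor of order \(k\) of \(Du\) vanishes. The integral over the \(j\)-th ball of the modulus of a minor of order \(i<k\) is a finite multiple of \(\rho_j^{k-i}\). Hence we can take the radii so small that \(\int_{X\setminus E}JF<\infty\). By the area formula, \(\Haus^k(F(X\setminus E))<\infty\) for both metrics, which give \(F\) the same metric differential almost everywhere. By \eqref{eq:paths}, \(F(C_j)\) is covered, for every \(m\), by \(2\cdot2^{km}\) sets of diameter at most \(c\,2^{-j-m}\) in the length metric. Thus \(\Haus^k(F(C_j))=O(2^{-jk})\), and \(\Haus^k(\Sigma)<\infty\).

Estimate \eqref{eq:paths} also shows that \(F\) is continuous for the length metric at the points of each \(C_j\). To reach \(F(x_\infty)\) from \(F(x)\), first leave the ball containing \(x\), if there is one, at a cost of at most \(c\,2^{-j}\). Then follow the segment to \(x_\infty\), going around the balls that it meets; along this path \(u=0\). So \(F\) is continuous at \(x_\infty\) too, and \((\rm i)\) follows.

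\step4{There are no cycles}
Let \(T\) be a metric \(k\)-cycle in \(\Sigma\), for either metric. Let \(\pi\colon\Sigma\to X\) and \(\pi'\colon\Sigma\to\R^k\) be the two projections. By the constancy theorem, \(\pi_\#T=\tau\cur X\) for some \(\tau\in\R\). Therefore, locally outside \(F(E)\), the current \(T\) is \(\tau\) times the current of the graph. As \(\partial B_j\) is disjoint from \(E\), we get \(\partial(T\llcorner F(B_j))=\tau F_\#\cur{\partial B_j}\). A compactly supported normal \(k\)-current in \(\R^k\) is determined by its boundary, so
\[
\pi'_\#\big(T\llcorner F(B_j)\big)=\tau d_j\cur{2^{-j}Q},\qquad\|T\|\big(F(B_j)\big)\geq|\tau|\,d_j\,2^{-jk}=|\tau|.
\]
The sets \(F(B_j)\) are disjoint and \(T\) has finite mass. Hence \(\tau=0\), and \(\spt(T)\subseteq F(E)\).

Partition \(F(E)\) into finitely many compact sets \(E_i\) of small diameter, and pick \(z_i\in E_i\). These sets are at positive distance from each other, so each \(T\llcorner E_i\) is a cycle. For Lipschitz functions \(g_0,\dots,g_k\) it follows that
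\[
T(g_0,g_1,\dots,g_k)=\sum\nolimits_i(T\llcorner E_i)\big(g_0-g_0(z_i),g_1,\dots,g_k\big).
\]
The right-hand side tends to zero with the diameters. Thus \(T=0\), which proves \((\rm ii)\).

Finally, suppose that \(\Leb(F)<\infty\). By Theorem \ref{thm:repr} there is a fundamental cycle, and its image under \(\ell_F\) is a cycle in \(\Sigma\) carrying \(F\). This cycle is non-zero, because \(F\) is not null-homologous in the product of a tubular neighbourhood of \(X\) with \(\R^k\). This contradicts \((\rm ii)\), and \((\rm iii)\) follows.
\end{proof}

Ntalampekos and Romney \cite{NR} proved that a length surface of finite area can be approximated by polyhedral surfaces of controlled area. The same example shows that approximation with bounded volume can fail in higher dimensions.

\begin{corollary}
For every \(k\geq3\) there is a geodesic metric \(\sfd\) on \(\mathbb S^k\), inducing the usual topology and with finite Hausdorff \(k\)-measure, with the following property. If the distances \(\sfd_i\) of a sequence of Riemannian metrics on \(\mathbb S^k\) converge uniformly to \(\sfd\), then their volumes tend to infinity.
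\end{corollary}
\begin{proof}
Let \(\sfd\) be the pull-back under \(F\) of the length metric of \(\Sigma\). Each coordinate \(F^a\) of \(F\) is \(1\)-Lipschitz for \(\sfd\). The functions \(F_i^a(x)\coloneqq\min_z\{F^a(z)+\sfd_i(x,z)\}\) are \(1\)-Lipschitz for \(\sfd_i\) and converge uniformly to \(F^a\). The corresponding maps satisfy \(\A(F_i)\leq(2k+1)^{k/2}\,{\rm vol}(\mathbb S^k,\sfd_i)\), while \(\A(F_i)\to\infty\) because \(\Leb(F)=\infty\).
\end{proof}

\end{document}
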